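\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HNN}{\mathrm{HNN}}
\newcommand{\hgt}{\operatorname{ht}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cy}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}
\newtheorem{prob}[theo]{Problem}

\title{Expanding maps of trees and conjugacy separability of mapping tori of free group endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the mapping torus of an arbitrary endomorphism of a finitely generated free group is conjugacy separable, and that so are all its finitely generated subgroups. These groups are residually finite by a theorem of Borisov and Sapir, and the case of automorphisms is due to Dahmani, Hughes, Kudlinska and Touikan. We reduce to that case by studying expanding self-embeddings of trees. They yield either a rigid splitting over cyclic subgroups or a relatively hyperbolic structure with virtually special Dehn fillings.
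\end{abstract}

\section{Introduction}

This paper is about the finite quotients of mapping tori and about the geometry that produces them.

The {\em mapping torus} of an endomorphism $\phi$ of a group $G$ is
$$\HNN_\phi(G)=\la G,t\mid tgt\iv=\phi(g),\ g\in G\ra .$$
For injective $\phi$ this is an ascending HNN extension. We are interested in the case when $G$ is the free group $F_k$ of finite rank $k$. Such mapping tori are coherent (Feighn and Handel \cite{FH}), they are hyperbolic unless they contain a Baumslag--Solitar subgroup (Mutanguha \cite{Mut}), and their conjugacy problem is decidable (Logan \cite{Lo}). Borisov and Sapir \cite{BS} proved, using polynomial maps over finite fields, that they are residually finite. They proved the same for every finitely generated linear group $G$.

A group is {\em conjugacy separable} if any two non-conjugate elements have non-conjugate images in some finite quotient. Residual finiteness is the case where one of the two elements is trivial. So the theorem of Borisov and Sapir suggests a question.

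\begin{prob}\label{pr}
Is $\HNN_\phi(F_k)$ conjugacy separable for every $\phi$?
\end{prob}

The strongest earlier result that we know of is due to Dahmani, Hughes, Kudlinska and Touikan \cite[Theorem A]{DHKT}: finitely generated free-by-cyclic groups are conjugacy separable. This settles Problem \ref{pr} for automorphisms. The answer is also positive for $k=1$, that is, for the groups $BS(1,d)$ (see \cite[Theorem 9]{Mol}). Minasyan and Zalesskii \cite{MZ} showed that virtually compact special hyperbolic groups are conjugacy separable. This applies to hyperbolic mapping tori of irreducible endomorphisms \cite{HW,Ag} and, by the recent preprint \cite{OAI}, to hyperbolic one-relator groups. However, a mapping torus that contains $BS(1,2)$ is neither virtually special nor virtually free-by-cyclic, and it need not be linear \cite{DS}.

We answer Problem \ref{pr} in full.

\begin{theo}\label{main}
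For every endomorphism $\phi$ of $F_k$, the group $\HNN_\phi(F_k)$ is conjugacy separable.
\end{theo}

Unlike residual finiteness, conjugacy separability is not in general inherited by subgroups, even of finite index. Here it is inherited by all finitely generated ones.

\begin{theo}\label{sub}
Let $\phi$ be an injective endomorphism of a free group $F$ of finite or infinite rank. Then every finitely generated subgroup of $\HNN_\phi(F)$ is conjugacy separable.
\end{theo}

Theorem \ref{main} is proved by induction on $k$. To state the inductive step, let $\phi$ be an injective endomorphism of $F=F_k$ and put $T=\HNN_\phi(F)$. Let $\deg\colon T\to\Z$ be the homomorphism that kills $F$ and sends $t$ to $1$. Its kernel $K=\bigcup_n t^{-n}Ft^n$ is locally free. Stabilizers are denoted by subscripts.

\begin{df}
A {\em subtorus of rank $r$} is a subgroup $\la F',s\ra\le T$, where $F'\le K$ is free of rank $r\ge0$, $\deg s>0$ and $sF's\iv\le F'$. An element of $T$ is {\em aperiodic} if its centralizer in $T$ is contained in $K$.
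\end{df}

A subtorus of rank $r$ is the mapping torus of an injective endomorphism of $F_r$.

\begin{theo}\label{str}
Suppose that $k\ge2$, that $\phi$ is injective and not surjective, and that $\phi(F)$ lies in no proper free factor of $F$. Then at least one of the following holds.
\begin{enumerate}
\item[(A)] $T$ acts without inversions on a simplicial tree $\Sigma$ with at least one edge. The vertex stabilizers are subtori of rank less than $k$. The group $K$ acts freely on the edges, with finitely many orbits. Every reduced path of five edges contains consecutive edges $e,e'$ such that $T_e\cap T_{e'}=1$ and $\la T_e,T_{e'}\ra$ contains an aperiodic element.
\item[(B)] $T$ is hyperbolic relative to subtori $P_1,\dots,P_m$ of rank less than $k$, and there is a finite set $\Omega\subset T\setminus\{1\}$ with the following property. If each $N_j$ is a finite index subgroup of $P_j\cap K$ that is normal in $P_j$ and misses $\Omega$, then $T/\la\!\la N_1,\dots,N_m\ra\!\ra$ is hyperbolic and virtually compact special.
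\end{enumerate}
\end{theo}

The proof of Theorem \ref{str} starts from Mutanguha's expanding relative immersions \cite{Mut}, and virtual specialness comes from the cubulation of Hagen and Wise \cite{HW}. For other relatively hyperbolic structures on mapping tori see \cite{Kr,Lin}.

The plan of filling vertex groups in one case and peripheral subgroups in the other follows \cite{DHKT}. There, cyclic splittings are handled through separability of double cosets. We use the aperiodic elements of (A) instead, so that the induction has to carry nothing except conjugacy separability. The theorems of \cite{BS} and \cite{DHKT} are ingredients of our proof; we do not reprove them.

\begin{rk}\label{inj}
The mapping torus of any endomorphism of $F_k$ is also the mapping torus of an injective endomorphism of a finitely generated free group \cite{Kap}. So it suffices to prove Theorem \ref{main} for injective $\phi$. The theorem does not extend to all linear groups: $\mathrm{SL}_3(\Z)$ is not conjugacy separable \cite{St}, and hence neither is the mapping torus of its identity map.
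\end{rk}

Section 2 deduces Theorems \ref{main} and \ref{sub} from Theorem \ref{str}, which is proved in Section 3. Section 4 contains two applications and two questions.

\section{HNN extensions and fillings}

Write $g\approx h$ if $g,h\in T$ are conjugate in every finite quotient of $T$. This implies $\deg g=\deg h$. Up to the proof of Theorem \ref{main}, we assume that {\em all subtori of rank less than $k$ are conjugacy separable}.

Suppose first that (A) holds. For an edge $e$, two of the edges $t^ne$ lie in the same $K$-orbit, so $T_e\not\le K$. As $T_e\cap K=1$, the group $T_e$ is infinite cyclic, generated by an element $\tau_e$ of positive degree.

For a vertex $v$ and $i\ge1$, let $N^i_v$ be the intersection of $K$ with all subgroups of index at most $i$ in $T_v$. It is normal in $T_v$ and has finite index in $K_v$. The groups $N_v^i$, over all $v$, generate a normal subgroup $N^i\le K$ of $T$. Put $Q_i=T/N^i$ and $\Sigma_i=N^i\backslash\Sigma$, and denote images by bars. Since $N^i$ is generated by elliptic elements, $\Sigma_i$ is a tree.

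The group $K$ is the fundamental group of a finite graph of groups with trivial edge groups, and $K/N^i$ is obtained by replacing each vertex group $K_v$ by $K_v/N_v^i$. Hence $N^i\cap T_v=N^i_v$, the group $K/N^i$ is finitely generated and virtually free, and $\Sigma_i$ is locally finite. The stabilizers of $\bar v$ and $\bar e$ in $Q_i$ are $T_v/N^i_v$ and $\la\bar\tau_e\ra$.

\begin{lemma}\label{Qi}
\begin{enumerate}
\item[(i)] Any given finite index normal subgroup of $T$ contains $N^i$ for all large $i$.
\item[(ii)] If $g\approx h$, then $g$ and $h$ are conjugate in every $Q_i$.
\item[(iii)] If $g$ is loxodromic on $\Sigma$, then for all large $i$ its axis embeds in $\Sigma_i$ as the axis of $\bar g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $i$ at least the index of the subgroup.

(ii) Fix an edge $e$. By local finiteness, some positive power $z$ of $\bar\tau_e$ fixes $a\bar e$ for all $a$ in a finite generating set of $Q_i$. Then $a\iv za$ fixes $\bar e$ and has the same degree as $z$, so it equals $z$. Thus $z$ is central. The group $Q_i/\la z\ra$ contains $K/N^i$ with finite index, so it is virtually free, hence conjugacy separable \cite{Dy}. Therefore $\bar g$ is conjugate to $\bar hz^n$ for some $n$, and comparing degrees gives $n=0$.

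(iii) Suppose that distinct edges $e,e'$ at a vertex $v$ satisfy $e'=ae$ with $a\in N^i$. The group $N^i$ moves vertices by even distances, so $a$ fixes $v$ and lies in $N^i_v$. At most one element of $K$ takes $e$ to $e'$, and the decreasing sequence $N^i_v$ has trivial intersection. So $\bar e\ne\bar e'$ for large $i$. Up to powers of $g$, the axis contains only finitely many pairs of consecutive edges.
\end{proof}

\begin{lemma}\label{ell}
If $g\approx h$ and both are elliptic on $\Sigma$, then they are conjugate.
\end{lemma}

\begin{proof}
Let $n=\deg g$. Choose representatives $v_j$ of the $T$-orbits of vertices. We may assume that $g$ fixes $v_a$ and $h$ fixes $v_b$. There are finitely many $T_{v_j}$-orbits of edges at $v_j$. So there is a finite set $\Theta_j\subset T_{v_j}$ that contains $\{g,h\}\cap T_{v_j}$ and a $T_{v_j}$-conjugate of every element of degree $n$ fixing an edge at $v_j$. As $T_{v_j}$ is conjugacy separable, we can fix $i$ such that, for all $j$, elements of $\Theta_j$ that are conjugate in $T_{v_j}/N^i_{v_j}$ are conjugate in $T_{v_j}$.

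By Lemma \ref{Qi}, $\bar g=c\bar hc\iv$ with $c\in Q_i$. So $\bar g$ fixes the reduced path from $\bar v_a$ to $c\bar v_b$. Lift its edges separately to edges $e_1,\dots,e_r$ of $\Sigma$, and let $g_l\in T_{e_l}$ be the element with image $\bar g$. Put $g_0=g$ and $g_{r+1}=h$.

For $0\le l\le r$, write the $l$-th vertex of the path as $u\bar v_j$ with $u\in Q_i$. The conjugacy class of $u\iv\bar gu$ in $T_{v_j}/N^i_{v_j}$ does not depend on the choice of $u$. It contains the image of an element of $\Theta_j$ conjugate in $T$ to $g_l$, and the image of one conjugate in $T$ to $g_{l+1}$. By the choice of $i$, the elements $g_l$ and $g_{l+1}$ are conjugate in $T$.
\end{proof}

In the next lemma, subgroups of finite index are used to control a conjugator. This is in the spirit of Minasyan's centralizer condition \cite{Min}.

\begin{lemma}\label{lox}
If (A) holds, then $T$ is conjugacy separable.
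\end{lemma}

\begin{proof}
Let $g\approx h$. By Lemmas \ref{Qi} and \ref{ell} we may assume that both are loxodromic. Choose $c_i\in Q_i$ with $c_i\bar hc_i\iv=\bar g$. On the axis of $h$ choose consecutive edges $e,e'$, in this order and oriented in the direction of translation, such that $\la\tau_e,\tau_{e'}\ra$ contains an aperiodic element $w$. Let $v$ be their common vertex and put $\tau=\tau_e$.

For large $i$, the element $c_i$ takes the oriented axis of $\bar h$ to that of $\bar g$. Multiply $c_i$ on the left by a power of $\bar g$ and pass to a subsequence, so that $c_i\bar e$ is the image of one fixed oriented edge of the axis of $g$. That edge lies in the $T$-orbit of $e$. After conjugating $g$, it is $e$ itself. Then $c_i=\bar\tau^{n_i}$ with $n_i\in\Z$. Passing to a further subsequence, we may assume that $n_i$ converges to some $\nu$ in the profinite completion $\widehat\Z$.

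We claim that $\nu\in\Z$. Let $e''$ be the edge following $e$ on the axis of $g$. Then $c_i\bar e'=\bar e''$, so $c_i$ conjugates $\bar\tau_{e'}$ to $\bar\tau_{e''}$. Write $w$ as a word in $\tau,\tau_{e'}$, and let $w'$ be the same word in $\tau,\tau_{e''}$. Then
$$\tau^{n_i}w\tau^{-n_i}=w'\quad\text{in }T_v/N^i_v .$$
Fix $m\ge1$ and an integer $r\equiv\nu\pmod m$. The group $U=T_v\cap\deg\iv(m\Z)$ is a subtorus of the same rank as $T_v$, so it is conjugacy separable. It contains $w$ and $w'$, which have degree $0$. For large $i$, the element $\tau^{n_i-r}$ lies in $U$ and conjugates $\tau^rw\tau^{-r}$ to $w'$ modulo $N^i_v$. Any given finite index subgroup of $U$ contains $N_v^i$ for large $i$. Hence $\tau^rw\tau^{-r}$ and $w'$ are conjugate in $U$. So there is $b_m\in T$ with
$$b_mwb_m\iv=w',\qquad \deg b_m\equiv\nu\deg\tau\pmod m .$$
Since $w$ is aperiodic, all the $b_m$ have the same degree. Thus $\nu\deg\tau$ is an integer. As $\widehat\Z/\Z$ is torsion-free, the claim follows.

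Any given finite quotient of $T$ kills $N^i$ and $\tau^{n_i-\nu}$ for large $i$. So $\tau^\nu h\tau^{-\nu}=g$ in every finite quotient. Since $T$ is residually finite \cite{BS}, this equality holds in $T$.
\end{proof}

We turn to case (B). Let $S$ be a finite generating set of a group $G$ that contains a generating set $S_j$ of each of the subgroups $P_1,\dots,P_m$. The {\em cusped space} \cite{GM} is obtained from the Cayley graph by attaching a horoball to each coset $gP_j$. The horoball has vertices $(y,n)$, where $y\in gP_j$ and $n\ge0$ is the {\em depth}, with $(y,0)=y$. Edges join $(y,n)$ to $(y,n+1)$, and to $(y',n)$ whenever $y\iv y'$ has $S_j$-length between $1$ and $2^n$. We need the Dehn filling theorem with a uniform hyperbolicity constant.

\begin{theo}[\cite{Os,GM}, {\cite[Section 2]{AGM}}]\label{DF}
Let $G$ be torsion-free and hyperbolic relative to $P_1,\dots,P_m$. There is $\delta$ such that for every finite $E\subset G$ there is a finite $\Omega'\subset G\setminus\{1\}$ with the following property. If the subgroups $N_j\lhd P_j$ miss $\Omega'$, then $E$ and the groups $P_j/N_j$ inject into $\bar G=G/\la\!\la N_1,\dots,N_m\ra\!\ra$, and the cusped space of $\bar G$ relative to the $P_j/N_j$, built from the images of $S$ and $S_j$, is $\delta$-hyperbolic. If moreover all $P_j/N_j$ are hyperbolic, then so is $\bar G$.
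\end{theo}

\begin{lemma}\label{fill}
If (B) holds, then $T$ is conjugacy separable.
\end{lemma}

\begin{proof}
Let $g\approx h$, both of word length at most $\rho_0$, where $\rho_0\ge1$. Let $\delta$ be given by Theorem \ref{DF}. There is an integer $\rho\ge\rho_0$ such that an isometry of a $\delta$-hyperbolic space that moves the ends of a geodesic by at most $\rho_0$ moves all its points by at most $\rho$. Put $R=2^{2\rho+1}\rho$, and let $E$ be the ball of radius $3R$ in $T$.

As $P_j$ is conjugacy separable, it has a finite index normal subgroup $L_j$ that misses $\Omega\cup\Omega'$ and such that elements of $E\cap P_j$ conjugate in $P_j/L_j$ are conjugate in $P_j$. Fill along $N_j=L_j\cap K$. By (B) and \cite{MZ}, the quotient $\bar T$ is conjugacy separable. So $\bar h=c\iv\bar gc$ for some $c\in\bar T$.

Take a geodesic from $1$ to $c$ in the cusped space of $\bar T$. List in order its vertices $(y_0,n_0),\dots,(y_r,n_r)$ of depth at most $\rho+1$. Each is joined to its $\bar g$-image by a path of length at most $\rho$, which stays at depth at most $2\rho+1$. Hence $y_l\iv\bar gy_l$ is the image of an element $g_l\in T$ of length at most $R$. This element is unique because $E$ injects, so $g_0=g$ and $g_r=h$. If $n_l=\rho+1$, the path stays in a single horoball, over a coset of some $P_j/N_j$, and then $g_l\in P_j$.

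Suppose that two consecutive vertices of the list are adjacent. Then $y_l\iv y_{l+1}$ lifts to an element $u$ of length at most $R$, and $g_{l+1}=u\iv g_lu$ because both sides lie in $E$. Otherwise the two vertices have depth $\rho+1$ and lie in the same horoball. Then $g_l,g_{l+1}\in E\cap P_j$ are conjugate in $P_j/N_j$, hence in $P_j$. So $g$ is conjugate to $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{inj} we may take $\phi$ injective. We use induction on $k$. The case $k=0$ is trivial, and the case $k=1$ is \cite[Theorem 9]{Mol}. Let $k\ge2$. If $\phi$ is surjective, apply \cite[Theorem A]{DHKT}. If $\phi(F)$ lies in a proper free factor $F'$, then $T=\la F',t\ra$ is a subtorus of smaller rank. Otherwise apply Theorem \ref{str} and Lemma \ref{lox} or Lemma \ref{fill}.
\end{proof}

Recall that $H\le G$ is {\em malnormal} if $H\cap gHg\iv=1$ for all $g\in G\setminus H$. The following is a variant of an embedding theorem of Chong and Wise \cite{CW}; we include a direct proof.

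\begin{lemma}\label{emb}
Let $A$ and $B$ be finitely generated free groups and $\theta\colon A\to A*B$ a homomorphism. Then
$$H=\la A*B,t\mid tat\iv=\theta(a),\ a\in A\ra$$
is a malnormal subgroup of the mapping torus of an endomorphism of a finitely generated free group.
\end{lemma}

\begin{proof}
The group $H$ is the mapping torus of the endomorphism of $A*B_0*B_1*\cdots$, with $B_0=B$, that equals $\theta$ on $A$ and shifts the copies $B_i$ of $B$. No power of it kills a non-trivial element of $B_0*B_1*\cdots$. So $B$ and $t$ generate $B*\la t\ra$ in $H$.

Let $C$ be free on $x,y$, and let $d_1,\dots,d_r$ be a basis of $D=B*C$. Define $\psi\colon D\to C$ by $\psi(d_i)=x^iy^ix^i$. The Stallings graph of $\psi(D)$ is an $x$-path with vertices $-r,\dots,r$, based at $0$, together with a path labelled $y^i$ from $i$ to $-i$ for each $i\ge1$. It follows that $\psi$ is injective and strictly increases the length of every non-trivial element. The label of a cyclically reduced loop contains, as a cyclic word, a subword $x^{\pm1}y^{\pm i}x^{\pm1}$, which can be read at only one place in the graph. So $\psi(D)$ is malnormal in $C$.

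Put $D_0=D$ and $D_{m+1}=B*\psi(D_m)\le D$, so that
$$D_m=B*\psi(B)*\cdots*\psi^{m-1}(B)*\psi^m(D).$$
If $M$ is malnormal in $C$, then $B*M$ is malnormal in $B*C$. Hence each $D_m$ is malnormal in $D$. So are its free factors, and so is the increasing union $B_\infty=B*\psi(B)*\cdots$. Moreover $\bigcap_m D_m=B_\infty$. Indeed, the $C$-syllables of an element of the intersection are $\psi$-images of shorter elements of the intersection, and we can use induction on length.

In $T_0=\HNN_\psi(D)$, the subgroup $H_0=\la B_\infty,t\ra$ is again $B*\la t\ra$. We claim that it is malnormal. Let $cgc\iv=h$ with $c\in T_0$ and non-trivial $g,h\in H_0$. After multiplying and conjugating by powers of $t$, and inverting $g,h$ if necessary, we have $c\in D$, $g=ut^n$ and $h=vt^n$, with $u,v\in B_\infty$ and $n\ge0$. If $n=0$, then $c\in B_\infty$ by malnormality. If $n>0$, then $c=v\psi^n(c)u\iv$, so $c\in D_m$ implies $c\in D_{m+n}$. Again $c\in B_\infty$, which proves the claim.

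The amalgam $H*_{H_0}T_0$ is the mapping torus of the endomorphism of $A*D$ given by $\theta$ and $\psi$. In its Bass--Serre tree, an element that fixes two vertices of type $H$ fixes two edges at a vertex of type $T_0$, and so is trivial. Thus $H$ is malnormal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
By \cite[Theorem 1.2]{FH}, a finitely generated subgroup of $\HNN_\phi(F)$ is free or has a presentation as in Lemma \ref{emb}. Non-trivial free groups have such presentations too, with $A=1$. Two elements of a malnormal subgroup that are conjugate in the ambient group are conjugate in the subgroup. So a malnormal subgroup of a conjugacy separable group is conjugacy separable, and Theorem \ref{main} finishes the proof.
\end{proof}

\section{Expanding maps of trees}

We now prove Theorem \ref{str}, whose hypotheses are in force throughout this section.

\begin{df}
A {\em model} of $\phi$ is a pair $(X,f)$. Here $X$ is a simplicial tree with at least one edge, on which $F$ acts minimally with trivial edge stabilizers. The map $f\colon X\to X$ is continuous and injective, takes vertices to vertices, and satisfies $f(ax)=\phi(a)f(x)$. The model is {\em expanding} if, for some $F$-invariant path metric, some power of $f$ multiplies all distances by at least $2$.
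\end{df}

In a model, $F\backslash X$ is finite and the vertex stabilizers are proper free factors of $F$. There are no inversions, since $F$ is torsion-free.

\begin{theo}[Mutanguha \cite{Mut}]\label{mut}
Every injective non-surjective endomorphism of $F$ has a model in which, for each edge $e$, the number of edges of $f^n(e)$ is unbounded.
\end{theo}

Give the edges length $1$ and make $f$ linear on each edge. Then this model is expanding. Indeed, let $m$ be the number of orbits of edges. The slopes of $f^m$ are positive integers. If $f^m$ had slope $1$ somewhere on $e$, then $e,f(e),\dots,f^m(e)$ would be single edges, two of them in the same orbit, and every $f^n(e)$ would be a single edge.

The {\em limit tree} $Y$ of a model is the direct limit of $X\xrightarrow{f}X\xrightarrow{f}\cdots$. Its points are the classes $[x,n]=[f(x),n+1]$, and $T$ acts on it by
$$a[x,n]=[\phi^n(a)x,n]\quad(a\in F),\qquad t[x,n]=[f(x),n].$$
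Identify $x\in X$ with $[x,0]$. Then $t$ restricts to $f$, and $Y$ is the increasing union of the simplicial trees $X_n=t^{-n}X$. Let $V$ be the union of their vertex sets; it is $T$-invariant. We often use the following normalization. Given finitely many points of $Y$ and elements of $T$, we can apply a large power of $t$ so that the points lie in $X$ and the elements, after conjugation, have the form $at^n$ with $a\in F$.

\begin{lemma}\label{lim}
A non-trivial element of $K$ fixes at most one point of $Y$. The group $K$ has finitely many orbits in $V$, and $T_v$ is a subtorus of rank less than $k$ for each $v\in V$.
\end{lemma}

\begin{proof}
By normalization, the first two statements follow from the corresponding ones for $F$ acting on $X$. In particular $T_v\not\le K$. Choose $s\in T_v$ of least positive degree. We may assume that $v$ is a vertex of $X$ and $s=at^m$ with $a\in F$. Then $sF_vs\iv\le F_v$ and $s^{-n}Fs^n=t^{-mn}Ft^{mn}$ for $n\ge0$. Hence $K_v=\bigcup_n s^{-n}F_vs^n$ and $T_v=\la F_v,s\ra$.
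\end{proof}

\begin{lemma}\label{aper}
Suppose that the model is expanding. Then a non-trivial element of $T$ fixes at most one point of $Y$. If $\tau,\sigma\in T\setminus K$ fix distinct points, then $\la\tau\ra\cap\la\sigma\ra=1$ and $\la\tau,\sigma\ra$ contains an aperiodic element.
\end{lemma}

\begin{proof}
An element $at^n$ with $a\in F$ and $n>0$ maps $X$ into itself, and has a power that at least doubles all distances in $X$. With Lemma \ref{lim}, this gives the first statement, and hence $\la\tau\ra\cap\la\sigma\ra=1$.

The group $W=\la\tau,\sigma\ra\cap K$ contains $\tau^{\deg\sigma}\sigma^{-\deg\tau}\ne1$. Suppose that all its elements have fixed points. Any two of them have a common fixed point, by Serre's lemma applied in some $X_n$. So $W$ has exactly one fixed point. Both $\tau$ and $\sigma$ normalize $W$, so both fix this point, a contradiction.

Thus some $w\in W$ has no fixed point. Suppose that $w$ commutes with an element $z$ of positive degree. We may assume that $w\in F$ and that $z$ embeds $X$ in itself, at least doubling distances. Then $z$ preserves the axis of $w$. For $x$ on the axis,
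$$d(x,wx)=d(zx,wzx)=d(zx,zwx)\ge2d(x,wx),$$
which is impossible. So $w$ is aperiodic.
\end{proof}

Let $(X,f)$ be the expanding model of Theorem \ref{mut}. Its {\em transition graph} has the $F$-orbits of edges as vertices, with an arrow from $[e]$ to $[e']$ for each edge of $[e']$ in $f(e)$. Every vertex has an incoming arrow. Otherwise $f(X)$ would lie in one component of the complement of an orbit of open edges. Then $\phi(F)$ would lie in the stabilizer of that component, which is a proper free factor.

Choose a strongly connected component $\mathcal E$ of the transition graph that receives no arrows from outside. Each of its vertices lies on a directed cycle. Collapse all edges of $X$ whose orbits are not in $\mathcal E$. This gives a minimal $F$-tree $X'$. The union of the collapsed edges is $f$-invariant, so $f$ induces a map $f'$ on the vertices of $X'$, which we extend over the edges by geodesics. Edges go to non-degenerate paths, and distinct edges go to paths with no common edge. So $f'$ is injective, and $(X',f')$ is a model with transition graph $\mathcal E$. Let $\lambda\ge1$ be the Perron--Frobenius eigenvalue of the adjacency matrix of $\mathcal E$.

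\begin{lemma}\label{one}
If $\lambda=1$, then (A) holds.
\end{lemma}

\begin{proof}
The matrix is a permutation matrix, so $f'$ takes edges to edges and the limit tree $Y'$ of $(X',f')$ is simplicial. Let $\Sigma$ be its barycentric subdivision. The group $K$ acts freely on the edges, with finitely many orbits. Midpoints have infinite cyclic stabilizers, which are subtori of rank $0$. Lemma \ref{lim} covers the other vertices.

Let $Y$ be the limit tree of $(X,f)$. An edge $e$ of $Y'$ lies in $X'_n$ for all large $n$, and then corresponds to an uncollapsed closed edge $e_n$ of $X_n$. The arcs $e_n\supseteq e_{n+1}\supseteq\cdots$ shrink to a single point $p(e)\in Y$, because $(X,f)$ is expanding. The map $p$ is $T$-equivariant. If $e$ and $e'$ are disjoint, then so are $e_n$ and $e'_n$, and hence $p(e)\ne p(e')$.

Assign the point $p(e)$ to both halves of $e$. The first and last edges of a reduced path of five edges in $\Sigma$ lie in disjoint edges of $Y'$. So some two consecutive edges of the path are assigned different points. Apply Lemma \ref{aper} to the generators of their stabilizers.
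\end{proof}

From now on $\lambda>1$, and we rename $(X',f')$ as $(X,f)$. Assign lengths to the edges by a positive eigenvector, and parametrize $f$ so that it multiplies all distances by $\lambda$. The model is then expanding. Its limit tree $Y$ is an $\mathbb R$-tree, and each $g\in T$ multiplies distances in $Y$ by $\lambda^{\deg g}$. All arcs below are compact and non-degenerate, and $|\alpha|$ is the length of $\alpha$.

Let $e_1,\dots,e_r$ represent the $F$-orbits of edges of $X$, with lengths between $l_0>0$ and $l_1$. A coset $s=gF$ determines a simplicial tree $X_s=gX\subset Y$ and a {\em height} $\hgt(s)=-\deg g$. A {\em tile at level $s$} is an edge of $X_s$; the level is part of the data. The length of such a tile is between $l_0\lambda^{-\hgt(s)}$ and $l_1\lambda^{-\hgt(s)}$. The group $T$ acts freely on the tiles, with finitely many orbits.

The {\em successor} $s^+=gt\iv F$ of $s$ is well defined and has height $\hgt(s)+1$. Every tile at level $s$ is a union of tiles at level $s^+$. Write $s\le q$ if $q$ is $s$ or an iterated successor of $s$. For each $s$ we have $s\le t^{-n}F$ for all large $n$. So any two levels $s,s'$ have a least upper bound $s\vee s'$.

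Call a line in $Y$ {\em dense} if it is the axis of elements of $K$ with arbitrarily small positive translation lengths. We use a standard observation about actions with trivial arc stabilizers:
\begin{quote}
$(*)$ If the axes of $a,b\in K$ share an arc longer than twice the sum of the translation lengths, then the axes coincide.
\end{quote}
Indeed, a commutator of $a^{\pm1}$ and $b^{\pm1}$ then fixes an arc, so $a$ and $b$ commute by Lemma \ref{lim}. In particular, two dense lines that share an arc are equal.

\begin{lemma}\label{dense}
If $Y$ contains a dense line, then (A) holds.
\end{lemma}

\begin{proof}
Every arc of $Y$ contains a tile. As the transition graph is strongly connected, it contains a $T$-translate of each $e_j$. Since $T$ permutes the dense lines, every tile lies in exactly one of them.

We use Guirardel's skeleton construction \cite{Gui}. Let $\Sigma$ be the bipartite graph whose vertices are the points of $V$ and the dense lines, with an edge $(v,\ell)$ whenever $v\in\ell$. It is connected, because every line meets $V$ and an arc between points of $V$ is a finite union of tiles. A reduced path $v_0,\ell_1,v_1,\dots,\ell_n,v_n$ gives arcs $[v_{i-1},v_i]\subset\ell_i$ such that consecutive ones meet only in their common end. Their union is an arc, so $v_0\ne v_n$. Thus $\Sigma$ is a tree.

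For each edge $(v,\ell)$ and all large $n$, some edge of $X_n$ starts at $v$ and lies in $\ell$. This oriented edge determines $(v,\ell)$. So $K$ has at most $2r$ orbits of edges in $\Sigma$. If $a\in K$ fixes $(v,\ell)$, then $a^2$ fixes $\ell$ pointwise, so $a=1$. A reduced path of five edges contains consecutive edges $(v,\ell),(v',\ell)$ with $v\ne v'$, and Lemma \ref{aper} applies to their stabilizers.

By Lemma \ref{lim}, it remains to describe $T_\ell$. It is finitely generated, because $T$ and the edge stabilizers are, and $T\backslash\Sigma$ is finite. Write $T_\ell=K_\ell\rtimes\la\sigma\ra$ with $\deg\sigma>0$. The group $K_\ell$ acts faithfully on $\ell$, and by translations since it is torsion-free. Being abelian, non-trivial and locally free, it embeds in $\mathbb Q$. So $\sigma$ acts on it as multiplication by a rational number $d=\pm\lambda^{\deg\sigma}$. As $\lambda$ is an algebraic integer, $d\in\Z$. By finite generation, $T_\ell=\la a,\sigma\ra$ for a single $a\in K_\ell$, and $\sigma a\sigma\iv=a^d$. So $T_\ell$ is a subtorus of rank $1<k$.
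\end{proof}

For the rest of the section we assume that {\em there is no dense line}, and we prove (B). The next two lemmas play the role of the stabilization of pullbacks in \cite{Mut}, and of Moss\'e's recognizability theorem for substitutions \cite{Mos}.

\begin{lemma}\label{fin}
For any arcs $\alpha,\beta\subset Y$, only finitely many $a\in K$ satisfy $a\alpha\subseteq\beta$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $a_i\in K$ such that the arcs $a_i\alpha$ lie in $\beta$, have the same orientation, and converge. They are distinct by Lemma \ref{lim}. For large $i$, the element $a_{i+1}a_i\iv$ shifts $a_i\alpha$ along $\beta$ by a small non-zero amount. So its axis contains $a_i\alpha$, and its translation length tends to $0$. By $(*)$ these axes eventually coincide, and form a dense line.
\end{proof}

\begin{lemma}\label{over}
There is a constant $C$ such that any tiles $\epsilon,\epsilon'$ at levels $s,s'$ satisfy
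$$|\epsilon\cap\epsilon'|\le C\lambda^{-\hgt(s\vee s')}.$$
\end{lemma}

\begin{proof}
We may assume that $\alpha=\epsilon\cap\epsilon'$ is an arc. The quantity $|\alpha|\lambda^{\hgt(s\vee s')}$ is $T$-invariant, so we may also assume that $3l_1\le|\alpha|<3\lambda l_1$. It is then enough to bound $\hgt(s\vee s')$ from above.

Both $s$ and $s'$ now have negative height. Let $q\ge s$ and $q'\ge s'$ have height $0$. The arc $\alpha$ contains a tile $\eta$ at level $q$. Since $\eta\subset X_{q'}$, some tile $\eta'$ at level $q'$ has $|\eta\cap\eta'|\ge l_0/2$. Translating by an element of $K$, we get
$$q=F,\quad \eta=e_j,\quad q'=aF,\quad \eta'=ae_{j'}\qquad(a\in K).$$
Cut $e_1,\dots,e_r$, once and for all, into finitely many arcs of length at most $l_0/4$. Then $a$ maps one of these arcs into $e_j$. By Lemma \ref{fin}, $a$ belongs to a finite set that does not depend on $\epsilon,\epsilon'$. This bounds the height of $F\vee aF$, and $s\vee s'\le F\vee aF$.
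\end{proof}

The following count is the heart of case (B).

\begin{lemma}\label{rh}
Let $v_1,\dots,v_m$ represent the $T$-orbits in $V$. Then $T$ is hyperbolic relative to the groups $P_j=T_{v_j}$.
\end{lemma}

\begin{proof}
We use the criterion of Mart\'inez-Pedroza \cite{MP}. Suppose that a group acts cocompactly, with finite edge stabilizers, on a connected $2$-complex in which every integral $1$-cycle $\gamma$ bounds an integral $2$-chain of $\ell^1$-norm at most $\mathrm{const}\cdot\|\gamma\|_1$. Then the group is hyperbolic relative to representatives of the conjugacy classes of vertex stabilizers.

Let $Z$ have vertex set $V$ and one edge for each tile, joining the ends of the tile. For each tile $\epsilon$ at level $s$, attach a $2$-cell $D_\epsilon$ along $\epsilon$ followed by the reverse of its subdivision at level $s^+$. Reversing the orientation of $\epsilon$ changes the sign of $D_\epsilon$. The complex $Z$ is connected, and $T$ acts on it cocompactly and freely on edges. The $P_j$ are pairwise non-conjugate by Lemma \ref{aper}. Every integral $1$-cycle is a sum of closed edge paths without cancellation. So it suffices to fill a closed path $\gamma=\epsilon_1\cdots\epsilon_n$, where $\epsilon_i$ is an oriented tile at level $s_i$.

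Choose a level $q_0\ge s_1,\dots,s_n$. Let $\mu$ be the sum of the cells $D_\eta$, taken over all $i$, all levels $q$ with $s_i\le q<q_0$, and all tiles $\eta\subseteq\epsilon_i$ at level $q$, oriented as $\epsilon_i$. Then $\partial\mu$ is $\gamma$ minus the subdivision of $\gamma$ at level $q_0$. This subdivision is a closed path in the tree $X_{q_0}$, so it is the zero chain. Thus $\partial\mu=\gamma$.

Call the occurrences of edges in the subdivided path {\em atoms}. For an atom $\alpha$ of $\epsilon_i$, let $\eta_q(\alpha)$ be the tile at level $q$ containing it, oriented as $\alpha$, and put
$$\mu_\alpha=\sum_{s_i\le q<q_0}\frac{|\alpha|}{|\eta_q(\alpha)|}\,D_{\eta_q(\alpha)} .$$
Then $\mu=\sum_\alpha\mu_\alpha$ as real chains.

Reduce the subdivided path to a point by cancelling adjacent inverse edges. This matches the atoms in pairs, each pair being one edge of $X_{q_0}$ crossed in opposite directions. Suppose that an atom $\alpha$ of $\epsilon_i$ is matched with an atom $\alpha'$ of $\epsilon_j$. Then $i\ne j$, since $\epsilon_i$ is an arc. In $\mu_\alpha+\mu_{\alpha'}$ all terms with $q\ge s_i\vee s_j$ cancel. Writing $h_{ij}=\hgt(s_i\vee s_j)$, we get
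$$\|\mu_\alpha+\mu_{\alpha'}\|_1\le\frac{2|\alpha|}{l_0}\sum_{h<h_{ij}}\lambda^h=\frac{2|\alpha|\lambda^{h_{ij}}}{l_0(\lambda-1)} .$$
For fixed $i$ and $j$, the atoms of $\epsilon_i$ matched with atoms of $\epsilon_j$ have total length at most $|\epsilon_i\cap\epsilon_j|$. By Lemma \ref{over}, these pairs together contribute at most $2C/(l_0(\lambda-1))$.

Finally, a matching produced by free reduction is non-crossing. So the pairs $\{i,j\}$ that occur are non-crossing sides and diagonals of an $n$-gon, and there are at most $2n$ of them. Hence $\|\mu\|_1\le4Cn/(l_0(\lambda-1))$.
\end{proof}

It remains to study the fillings. A {\em train track map} is a self-map of a finite connected graph that takes vertices to vertices and whose iterates all take edges to non-degenerate immersed paths. It is {\em expanding} if the lengths of these paths tend to infinity, and {\em irreducible} if its transition graph is strongly connected. We do not require $\pi_1$-injectivity.

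\begin{lemma}\label{tt}
Let $u\colon\Gamma\to\Gamma$ be an expanding train track map such that every arrow of its transition graph lies on a directed cycle. If the fundamental group of the mapping torus of $u$ is hyperbolic, then it is virtually compact special.
\end{lemma}

\begin{proof}
Suppose first that $u$ is irreducible. Then $u$ is onto, and $\Gamma$ has no vertices of valence one. By \cite[Theorem 1.1]{DKL}, the injective endomorphism induced by $u_*$ on $\pi_1\Gamma/\bigcup_n\ker u_*^n$ is also represented by an expanding irreducible train track map. The two endomorphisms have isomorphic mapping tori. By \cite[Theorem B]{HW}, if the mapping torus of a $\pi_1$-injective expanding irreducible train track map has hyperbolic fundamental group, then this group acts freely and cocompactly on a CAT(0) cube complex. By Agol's theorem \cite{Ag}, it is virtually compact special.

In general the transition matrix is a direct sum of irreducible matrices. Replacing $u$ by a power, which replaces the group by a subgroup of finite index, we may assume that it is a direct sum of positive matrices. Each block spans a connected invariant subgraph $\Gamma_i$, namely the image of any of its edges. These subgraphs meet only in vertices.

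The mapping torus of $u$ is therefore obtained by gluing the mapping tori of the $\Gamma_i$ to that of the vertex set $\Gamma^{(0)}$, along the mapping tori of the sets $\Gamma_i^{(0)}$. Each component of the mapping torus of a finite set is homotopy equivalent to a circle. This circle has non-zero degree, so it is $\pi_1$-injective. Thus our group is the fundamental group of a finite graph of groups with infinite cyclic edge groups. Each vertex group is infinite cyclic or is the fundamental group of the mapping torus of some $u|_{\Gamma_i}$.

The edge groups are quasiconvex. So the vertex groups are quasiconvex \cite[Proposition 1.2]{Bow}, hence hyperbolic, hence virtually compact special by the first paragraph. A hyperbolic group that splits as a finite graph of virtually compact special groups with quasiconvex edge groups is virtually compact special, by Wise's hierarchy theorem (\cite[Theorem 13.3]{Wi}, see also \cite[Theorem 10.2]{Ag}).
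\end{proof}

\begin{lemma}\label{spec}
The groups $P_j$ of Lemma \ref{rh} satisfy (B).
\end{lemma}

\begin{proof}
They are subtori of rank less than $k$ by Lemma \ref{lim}. A {\em turn} is a pair of distinct directions at a point of $V$. Consider the finitely many turns taken by the paths $f(e_1),\dots,f(e_r)$ at their interior vertices. For each of them, at most one element of $K$ takes the first direction to the second. If it exists, it is non-trivial and has a conjugate in some $P_j$. Let $\Omega$ consist of one such conjugate for each of these turns, together with the set $\Omega'$ of Theorem \ref{DF} for $E=\{1\}$.

Let the $N_j$ be as in (B), let $N$ be their normal closure, and put $\bar T=T/N$. The groups $P_j/N_j$ are virtually cyclic. By Theorem \ref{DF} they embed in $\bar T$, and $\bar T$ is hyperbolic. For $v=gv_j$ put $N_v=gN_jg\iv$. Let $R\lhd F$ be generated by the groups $N_v\cap F$, where $v$ runs over the vertices of $X$. Then
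\begin{equation}\label{eqN}
\phi(R)\le R,\qquad N=\bigcup_{n\ge0}t^{-n}Rt^n .
\end{equation}
So $\bar T$ is the mapping torus of the induced, possibly non-injective, endomorphism of $F/R$. The group $F/R$ is a free product of finitely many finite and infinite cyclic groups, so it is linear. By \cite[Theorem 1.6 and Remark 1.7]{BS}, $\bar T$ is residually finite. Since the groups $K_{v_j}/N_j$ are finite, there is a finite index normal subgroup $L\ge N$ of $T$ with $L\cap K_v=N_v$ for all $v\in V$.

Put $F'=F\cap L$. Then $\phi\iv(F')=F'$, so $\phi$ induces an automorphism $\bar\phi$ of the finite group $F/F'$. The vertex stabilizers of $F'$ in $X$ generate $R$. Hence $\Gamma=F'\backslash X$ is a finite graph with fundamental group $F'/R$, and $f$ induces a map $u\colon\Gamma\to\Gamma$. By (\ref{eqN}), the fundamental group of the mapping torus of $u$ is $\la F',t\ra/N$, which has finite index in $\bar T$. We check that Lemma \ref{tt} applies to $u$.

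Every turn taken by a path $f^n(e)$ at an interior vertex $v$ is a $T$-translate of one of the turns considered above. To see this, pull $v$ back along $f$ until it first becomes an interior point of an edge. By the choice of $\Omega$, no element of $N_v$ takes one direction of this turn to the other. So the two directions remain distinct in $\Gamma$. Thus $u$ is a train track map, and it is expanding because $\lambda>1$.

The edges of $\Gamma$ over $e_j$ are indexed by the elements $b\in F/F'$. An edge $ae_{j'}$ in $f(e_j)$ gives arrows $(b,j)\to(\bar\phi(b)\bar a,j')$, which form a bijection between the two fibres. Every arrow of the transition graph of $f$ lies on a directed cycle. Going around this cycle permutes the finite fibre, so a power of the cycle lifts to closed cycles. Hence every arrow of the transition graph of $u$ lies on a directed cycle.
\end{proof}

Lemmas \ref{one}, \ref{dense} and \ref{spec} cover all cases. This proves Theorem \ref{str}, and with it Theorems \ref{main} and \ref{sub}.

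\section{Twisted conjugacy, outer automorphisms, and two open problems}

Elements $u,v\in F_k$ are {\em $\phi$-twisted conjugate} if $v=xu\phi(x)\iv$ for some $x\in F_k$. This relation is decidable (see \cite{Lo}). Theorem \ref{main} shows that finite quotients detect it.

\begin{cy}
Let $\phi$ be any endomorphism of $F_k$, and suppose that $u$ and $v$ are not $\phi$-twisted conjugate. Then there is a finite quotient of $F_k$ on which $\phi$ induces an automorphism and in which $u$ and $v$ are still not twisted conjugate.
\end{cy}

\begin{proof}
Suppose that $c(ut)c\iv=vt$ in $T=\HNN_\phi(F_k)$. Multiplying $c$ on the right by a power of $ut$, we get $\deg c=0$. Conjugating by a large power $t^n$, we obtain $\phi^n(v)=x\phi^n(u)\phi(x)\iv$ in $F_k$ for some $x$. Every $w$ is twisted conjugate to $\phi(w)$, by means of $w\iv$. So $u$ and $v$ are twisted conjugate, a contradiction.

By Theorem \ref{main}, $ut$ and $vt$ are non-conjugate in some finite quotient of $T$. The image of $F_k$ in it is the required group.
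\end{proof}

The next statement extends \cite[Theorem B]{DHKT} to non-surjective endomorphisms.

\begin{cy}
For every endomorphism $\phi$ of $F_k$, the outer automorphism group of $T=\HNN_\phi(F_k)$ is residually finite.
\end{cy}

\begin{proof}
Present $T$ with $\phi$ injective and $k$ as small as possible. By \cite[Theorem B]{DHKT} we may assume that $\phi$ is not surjective. By Theorem \ref{main} and Grossman's criterion \cite{Gr}, it suffices to show that an automorphism preserving every conjugacy class is inner.

If $k=1$, then $T=\la a,t\mid tat\iv=a^d\ra$. Up to an inner automorphism, the automorphism fixes $t$. It sends $a$ to some $t^jat^{-j}$, so it is inner.

If $k\ge2$, then Theorem \ref{str} applies, and all subtori of smaller rank are proper subgroups. In case (A), $T$ acts on a tree with no global fixed point and with trivial stabilizers of paths of length five. In case (B), $T$ is hyperbolic relative to proper subgroups. As $T$ is not virtually cyclic, it is acylindrically hyperbolic in both cases \cite{MO,Os2}. In a torsion-free acylindrically hyperbolic group, every automorphism that preserves all conjugacy classes is inner \cite{AMS}.
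\end{proof}

Two questions remain. By Remark \ref{inj}, linearity of the base group is not enough for Theorem \ref{main}, but some classes between free and linear groups may be.

\begin{prob}
Is $\HNN_\phi(G)$ conjugacy separable whenever $G$ is a virtually compact special hyperbolic group?
\end{prob}

The finite quotients in \cite{BS} come directly from matrices over finite fields. Ours pass through cube complexes, and the proof gives no information about their form or size.

\begin{prob}
Can the conjugacy classes of $\HNN_\phi(F_k)$ be separated in groups $\mathrm{PGL}_r(\mathbb F_q)\rtimes\mathrm{Aut}(\mathbb F_q)$, by homomorphisms that send $F_k$ into $\mathrm{PGL}_r(\mathbb F_q)$ and $t$ to a power of the Frobenius automorphism, with explicit bounds on $r$ and $q$?
\end{prob}

\end{document}
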